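\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\skel}{skel}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{\textsc{Large Lattice Animals Lack Linear Length}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the line-like geometry of graphs of large diameter to bound the size of uniformly random polyominoes, lattice trees and bond animals in $\Z^d$. We prove that in every dimension $d\geq 2$ their diameter is smaller than their volume by a power: the size exponent satisfies $\nu<0.92$ in the plane and $\nu<0.85$ when $d\geq 3$.
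\end{abstract}

\section{Introduction}

This note shows that random lattice animals are sub-ballistic, with a power saving, in every dimension $d\geq2$. We write $\diam(A)$ for the diameter of an animal $A$ in its own graph metric, and $\spn(A)\leq\diam(A)$ for the $\ell^\infty$ diameter of its vertex set. The exponents that we obtain are
\[
\alpha=\frac{\kappa}{\kappa+q}\quad\text{and}\quad \beta=1-\frac{d-1}{d\kappa},
\qquad\text{where } \kappa=2\pi+5 \text{ and } q=\min\{d-1,2\}.
\]

\begin{theorem}
\label{thm:main}
Let $d\geq 2$, and let $A_n$ be a uniformly random site animal, lattice tree or bond animal of size $n$ in $\Z^d$. There exists $C=C(d)<\infty$ such that
\[
\P\bigl(\spn(A_n)\geq t n^{\alpha}\bigr)\leq e^{-t/C}
\qquad\text{and}\qquad
\P\bigl(\diam(A_n)\geq t n^{\beta}\bigr)\leq e^{-t/C}
\]
for every $n\geq2$ and $t\geq C\log^2 n$. In particular, with probability tending to one, $\spn(A_n)\leq n^{0.92}$ if $d=2$, $\spn(A_n)\leq n^{0.85}$ if $d\geq3$, and $\diam(A_n)\leq n^{0.96}$ for every $d\geq2$.
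\end{theorem}

Here a \textbf{site animal} is a finite connected induced subgraph of $\Z^d$ (a \emph{polyomino} when $d=2$), a \textbf{lattice tree} is a finite subtree of $\Z^d$, and a \textbf{bond animal} is a finite connected subgraph with at least one edge. The \textbf{monomers} of an animal are its vertices in the first two models and its edges in the third, and its \textbf{size} $|A|$ is the number of monomers. We fix one of the three models, call its members animals, and let $a_n$ be the number of animals of size $n$ up to translation.

\medskip

These are the standard lattice models of a branched polymer. It is predicted that $a_n\approx n^{-\theta}\lambda^n$ and $\spn(A_n)\approx n^{\nu}$, with exponents that depend only on $d$. Enumerations give $\nu\approx0.641$ for $d=2$ \cite{Jensen}, and Parisi and Sourlas \cite{PS} predicted that $\nu=1/2$ for $d=3$. Hara and Slade \cite{HS90,HS92} proved mean-field behaviour for lattice trees and bond animals in high dimensions, where $\nu=1/4$. Brydges and Imbrie \cite{BI} found exact formulas for a \emph{continuum} model, whose span in three dimensions has order $\sqrt n$ by a theorem of Kenyon and Winkler \cite{KW}. For the lattice models in low dimensions, it was open, as far as we know, to improve the trivial bound $\nu\leq 1$, or even to prove that $\spn(A_n)=o(n)$. The bound $o(n)$ for self-avoiding walk is a theorem of Duminil-Copin and Hammond \cite{DCH}. Our proof depends on branching and says nothing about that model.

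The exponents of Theorem~\ref{thm:main} are far from the predicted ones, and we do not improve the trivial lower bound $\nu\geq1/d$. The power saving is, however, enough to make Madras's inequality $\theta\geq(d-1)/d$ \cite{Madras} strict.

\begin{corollary}
\label{cor:count}
Let $d\geq2$ and $\lambda=\lim_{n\to\infty}a_n^{1/n}$. There exists $C=C(d)<\infty$ such that
\[
\frac1n\sum_{m=n}^{2n}a_m\lambda^{-m}\leq C\, n^{-\frac{d-1}{d}\left(1+\frac1\kappa\right)}\log^2n
\qquad\text{for every $n\geq2$.}
\]
\end{corollary}

\medskip

\noindent\textbf{Lengthy graphs and their tips.}
Our starting point is the theorem of Benjamini and Hutchcroft \cite{BH} that a bounded degree graph with diameter proportional to its volume resembles a line near many of its vertices. They take a longest geodesic and divide the graph into the Voronoi cells of its points. The cells have bounded mean size, so that, seen from a typical point of the geodesic, every distant cell is small compared with its distance.

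We use this idea as follows. If a line is cut in two, then the place of the cut can be recognised in each half, since it is a tip. A lengthy animal can therefore be cut up in many ways, each of which is nearly determined by the sequence of \emph{unmarked} pieces that it produces. If lengthy animals were common, there would be more such sequences than Madras's upper bound on $a_n$ allows.

To save a power we need a version of the idea that tolerates a mean cell size as large as $n^c$. The metric picture fails along the geodesic well before this. For example, take a path of length $L$ and attach to its $i$th vertex a tooth whose length is the largest power of two dividing $i$. The volume has order $L\log L$, yet every point of the path sees a long tooth on every scale. What survives is a statement about mass: a tooth of length $r$ is light compared with a stretch of the comb of length $r$. We therefore compare each cell with the total size of the cells that precede it.

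Let $T$ be a finite tree, and let $u=\gamma_1,\ldots,\gamma_L=v$ be the path between two of its vertices. The \textbf{cell} of $\gamma_j$ is the set of vertices whose nearest point on the path is $\gamma_j$. Writing $X_j$ for its size, we define
\begin{equation}
\label{eq:w}
w_T(u,v)=\prod_{j=1}^L\frac{s_j^2}{s_j^2+X_j^2},\qquad\text{where } s_j=1+X_1+\cdots+X_{j-1}.
\end{equation}
This weight is bounded below when $T$ is a path from $u$ to $v$, and is penalised by every cell that is comparable to its predecessors combined. Now let $f$ be an edge of the path between two vertices $x$ and $y$. Deleting $f$ leaves trees $T_x\ni x$ and $T_y\ni y$, containing the endpoints $f_x$ and $f_y$ of $f$ respectively, and we set
\[
W(f)=w_{T_x}(f_x,x)\,w_{T_y}(f_y,y).
\]
Theorem~\ref{thm:main} will follow by counting from the next theorem, which is deterministic. It says that a tree has few tips, and that cutting a lengthy tree usually creates two of them.

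\begin{theorem}
\label{thm:tips}
Let $T$ be a tree with $n$ vertices.
\begin{enumerate}
\item We have $\sum_{u,v\in T}w_T(u,v)\,w_T(v,u)\leq 2^{10}$.
\item If $B$ is a set of $R\geq1$ edges of the path between two vertices $x$ and $y$, then
\[
\sum_{f\in B}W(f)\geq R\left(\frac{R}{3n}\right)^{\kappa-1}.
\]
\end{enumerate}
\end{theorem}

The first item is an inequality of Kraft type. The quantity $-\log w_T$ is a discrete Marcinkiewicz integral, and the use of a maximal function to bound such integrals is classical \cite{FS}. The second item is also close in spirit to the dimension bounds for mean porous sets of Koskela and Rohde \cite{KR}.

\subsection{The skeleton of an animal}
\label{sec:skeleton}

To treat animals with cycles we need a spanning tree that behaves well under cutting. The \textbf{contact graph} of an animal is the animal itself in the first two models, and its line graph in the third. It is a connected graph on the monomers, with degrees at most $4d$. Order the monomers lexicographically by their midpoints, and order pairs of monomers by their smaller and then their larger element. The \textbf{skeleton} $\skel(A)$ is the minimal spanning tree of the contact graph for this order: it is the unique spanning tree such that every other edge is the largest on the cycle that it closes. This construction commutes with translations, and $\diam(A)\leq\diam(\skel(A))+1$.

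Deleting $k$ edges of $\skel(A)$ divides the monomers into $k+1$ animals, which we call \textbf{pieces}. (For lattice trees, the pieces are the resulting subtrees.) We use two properties of this operation.
\begin{enumerate}
\item[(S1)] The skeleton of each piece is the corresponding subtree of $\skel(A)$. This holds because any other contact edge of the piece closes the same cycle in that subtree as in $\skel(A)$.
\item[(S2)] The animal and the deleted edges can be recovered, up to translation, from the translation classes of the pieces with the endpoints of each deleted edge marked, together with one of at most $4d$ relative positions for the two endpoints of each deleted edge.
\end{enumerate}

\section{Proof}

Throughout, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line.

\medskip

\noindent\textbf{Counting animals.}
The classical concatenation argument \cite{Klarner,Klein} gives $a_ma_n\leq a_{m+n}$, and $a_n$ grows at most exponentially. Hence $\lambda=\lim_n a_n^{1/n}$ exists in $[1,\infty)$ and $a_n\leq\lambda^n$. Let $a_n(R)$ be the number of animals of size $n$ and span at least $R$. The first estimate below goes back to Janse van Rensburg \cite{JvR} (see also \cite{Bui}), the second is due to Madras \cite{Madras}, and the third is a variation on Madras's argument. We include proofs that cover all three models.

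\begin{lemma}
\label{lem:count}
For all integers $n,R\geq1$,
\begin{align}
a_n&\geq \lambda^n e^{-C\log^2(2n)}, \label{eq:lower}\\
a_n&\leq C\lambda^n n^{-(d-1)/d}, \label{eq:madras}\\
a_n(R)&\leq C\lambda^nR^{-q}. \label{eq:span}
\end{align}
\end{lemma}

\begin{proof}
Consider a rooted tree with degrees at most $4d$ and more than $m\geq1$ vertices. Descend from the root, always to the child with the largest subtree, until this subtree has at most $m$ vertices. It then has at least $m/4d$ vertices, and can be removed by deleting one edge. Apply this repeatedly to the skeleton of an animal of size $2n$, taking $m$ to be $n$ minus the number of monomers removed so far. We obtain $p\leq C\log(2n)$ pieces whose sizes $n_1,\ldots,n_p$ sum to $n$, and one remaining piece of size $n$. Since $\prod_i a_{n_i}\leq a_n$, property (S2) gives $a_{2n}\leq e^{C\log^2(2n)}a_n^2$. Iterating,
\[
n\log\lambda=\lim_{j\to\infty}2^{-j}\log a_{2^jn}\leq\log a_n+C\sum_{j\geq1}2^{-j}\log^2(2^jn),
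\]
which proves \eqref{eq:lower}.

For the upper bounds we \textbf{glue} animals. Let $\pr A\subseteq\Z^{d-1}$ be the projection of the vertex set of $A$ that forgets the first coordinate. Given animals $A$ and $A'$ and a vector $h\in\pr A-\pr A'$, consider the translates $A'+(z,h)$ as the integer $z$ decreases from $+\infty$. The $\ell^1$ distance between the vertex sets of $A$ and of the translate changes by at most one at each step, and at some point is zero. For site animals and lattice trees, stop when it first equals two and add a vertex joining the two animals (with two edges, in the case of trees). For bond animals, stop when it first equals one and add an edge joining them. The result has size $|A|+|A'|+1$, and removing the new monomer splits its contact graph into exactly two components, the two original animals.

If $|A|=|A'|=n$, then no other monomer splits the result into two components of size $n$, since removing any other monomer leaves a component of size at least $n+1$. Gluing is therefore at most two-to-one on triples $(A,A',h)$ with $|A|=|A'|=n$.

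Call a translation-invariant family $\cA$ of animals \textbf{increasing} if it contains every animal whose vertex set contains that of a member, and write $\cA_n$ for its translation classes of size $n$. We claim that if $\cA$ is increasing and $|\pr A-\pr A'|\geq g$ for all $A,A'\in\cA$, then
\begin{equation}
\label{eq:glue}
|\cA_n|\leq 2\lambda^{n+1}/g.
\end{equation}
Indeed, gluing shows that $b_n=g|\cA_n|/2$ satisfies $b_{2n+1}\geq b_n^2$. Thus $b_n^{2^j}\leq b_{2^j(n+1)-1}\leq g\lambda^{2^j(n+1)}$ for every $j$, and the claim follows by letting $j\to\infty$.

Apply \eqref{eq:glue} to the family $\{A:|\pr A|\geq g\}$. An animal of size $n$ has at least $n/d$ vertices, so by the Loomis--Whitney inequality one of its $d$ coordinate projections has at least $(n/d)^{(d-1)/d}$ points. This gives \eqref{eq:madras} by symmetry. An animal of span at least $R$ has a projection with at least $R$ points, which gives \eqref{eq:span} when $d=2$.

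Suppose finally that $d\geq3$. Let $\cA$ consist of the animals having two vertices whose difference $v$ satisfies $v_2\geq R$ and $v_3\geq0$. Let $\cB$ consist of those having two vertices whose difference $v'$ satisfies $v'_3\geq R$ and $v'_2\leq0$. By symmetry, $|\cA_n|=|\cB_n|\geq c\,a_n(R)$. Take $A\in\cA$ and $A'\in\cB$, and project to the plane of the second and third coordinates. The images contain lattice paths $Q$ and $Q'$ with displacements $\bar v=(v_2,v_3)$ and $\bar v'=(v_2',v_3')$, and $\det(\bar v,\bar v')\geq R^2$. For every $z\in\Z^2$, the doubly infinite paths $Q+\Z\bar v$ and $z+Q'+\Z\bar v'$ stay within bounded distance of two non-parallel lines, and so share a vertex by planarity. Hence $Q-Q'$ meets every coset of $\Z\bar v+\Z\bar v'$, and $|\pr A-\pr A'|\geq R^2$. Gluing members of $\cA$ to members of $\cB$, and then applying \eqref{eq:glue} to the increasing family $\cA\cap\cB$, we get
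\[
\tfrac12R^2|\cA_n|^2\leq|(\cA\cap\cB)_{2n+1}|\leq2\lambda^{2n+2}R^{-2}.
\]
This proves \eqref{eq:span}.
\end{proof}

We turn to the main argument, beginning with its deterministic part.

\begin{proof}[Proof of Theorem~\ref{thm:tips}]
For item 1, we first show that
\begin{equation}
\label{eq:kraft}
\sum_{u\in T}w_T(u,o)\leq4\qquad\text{for every vertex $o$.}
\end{equation}
Root $T$ at $o$ and descend from $o$ at random, as follows. At a vertex whose children have subtrees of sizes $n_1,\ldots,n_p$, give weight $1$ to stopping and weight $(n_i+1)^2$ to moving to the $i$th child, and choose an option with probability proportional to its weight. Fix $u$, and use the notation of \eqref{eq:w} for the path from $u$ to $o$. At $\gamma_j$, the option that we must take in order to end at $u$ has weight $s_j^2$. The children of $\gamma_j$ off the path have subtrees of total size $X_j-1$. Since $(a+1)^2+(b+1)^2\leq(a+b+1)^2$ for $a,b\geq1$, the other options have total weight at most $1+X_j^2$. As $s_j\geq j$, the descent ends at $u$ with probability at least
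\[
\prod_{j=1}^L\frac{s_j^2}{s_j^2+1+X_j^2}\geq w_T(u,o)\prod_{j\geq1}\frac1{1+j^{-2}}=\frac{\pi}{\sinh\pi}\,w_T(u,o)\geq\frac14w_T(u,o).
\]
Summing over $u$ gives \eqref{eq:kraft}.

Now let $o$ be a centroid of $T$, so that every component of $T\setminus\{o\}$ has at most $n/2$ vertices. Fix $u$ and $v$, use the notation of \eqref{eq:w} for the path from $u$ to $v$, and let $j$ be the index of the cell containing $o$. The cells of index greater than $j$ lie in a single component of $T\setminus\{o\}$, so that $s_j+X_j\geq(n+1)/2$. The products defining $w_T(u,v)$ and $w_T(u,o)$ have the same first $j-1$ factors. Bound each remaining factor of $w_T(u,o)$ using $s^2/(s^2+X^2)\geq s^2/(s+X)^2$. These bounds telescope, and show that the product of the remaining factors is at least
\[
\frac{s_j^2}{(n+1)^2}\geq\frac{s_j^2}{4(s_j+X_j)^2}\geq\frac18\cdot\frac{s_j^2}{s_j^2+X_j^2}.
\]
Thus $w_T(u,v)\leq8w_T(u,o)$, and likewise $w_T(v,u)\leq8w_T(v,o)$. Item 1 follows from \eqref{eq:kraft}.

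For item 2, let $x=\gamma_1,\ldots,\gamma_L=y$ be the path, let $X_1,\ldots,X_L$ be the sizes of its cells, and let $I=\{i:\{\gamma_{i-1},\gamma_i\}\in B\}$. For $i\leq j$ put $s_{ij}=1+X_i+\cdots+X_{j-1}$. We will prove that
\begin{equation}
\label{eq:transport}
\sum_{i\in I}\sum_{j=i}^L\log\left(1+\frac{X_j^2}{s_{ij}^2}\right)\leq(\pi+2)R\log\frac{3n}{R}.
\end{equation}
The left side is $-\sum_{f\in B}\log w_{T_y}(f_y,y)$. The same bound then holds with $x$ and $y$ exchanged, and item 2 follows from the inequality of arithmetic and geometric means, since $2(\pi+2)=\kappa-1$.

We regard the summand in \eqref{eq:transport} as mass sent from $i$ to the $j$th cell, and bound the mass that each cell receives. Put $z_j=X_1+\cdots+X_{j-1}$, so that the intervals $(z_j,z_{j+1}]$ partition $(0,n]$. For $z\in(z_j,z_{j+1}]$ define
\[
M(z)=\max_{i\in I,\ i\leq j}\frac{|I\cap[i,j]|}{z-z_i+1},
\]
where an empty maximum is zero. The denominator equals $s_{ij}+z-z_j\geq j-i+1$, so $M\leq1$.

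The set $\{M>t\}$ has Lebesgue measure at most $R/t$ for each $t>0$. This is the one-sided maximal inequality, and can be seen by considering a single server to which a job of duration $1/t$ arrives at time $z_i-1$ for each $i\in I$. If $M(z)>t$, then the work arriving in some interval $[z_i-1,z]$ exceeds the length of that interval, so the server is busy at time $z$. Its total busy time is $R/t$. Consequently,
\begin{equation}
\label{eq:maximal}
\int_0^nM(z)\,dz\leq\int_0^1\min\Bigl\{n,\frac Rt\Bigr\}\,dt=R\Bigl(1+\log\frac nR\Bigr)\leq R\log\frac{3n}R.
\end{equation}

Fix $j$, write $X=X_j$, and let $H(s)$ be the number of $i\in I$ with $i\leq j$ and $s_{ij}\leq s$. By considering the least such $i$, we see that $H(s)\leq(s+\delta)M(z_j+\delta)$ for every $0<\delta\leq X$. Substituting $s=X\tan\phi$ and choosing $\delta=2X\phi/\pi$, we obtain
\begin{align*}
\sum_{i\in I,\ i\leq j}\log\left(1+\frac{X^2}{s_{ij}^2}\right)
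&=\int_0^\infty\frac{2X^2H(s)}{s(s^2+X^2)}\,ds
=2\int_0^{\pi/2}H(X\tan\phi)\cot\phi\,d\phi\\
&\leq2X\int_0^{\pi/2}\Bigl(1+\frac2\pi\phi\cot\phi\Bigr)M\Bigl(z_j+\frac{2X\phi}\pi\Bigr)d\phi\\
&\leq(\pi+2)\int_{z_j}^{z_{j+1}}M(z)\,dz,
\end{align*}
where the last step uses $\phi\cot\phi\leq1$. Summing over $j$ and applying \eqref{eq:maximal} proves \eqref{eq:transport}.
\end{proof}

We can now cut up a lengthy animal and compare the two items of Theorem~\ref{thm:tips}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix integers $n\geq2$ and $k,R\geq1$. We treat two cases together, letting $\cE$ be the set of translation classes of animals $A$ of size $n$ such that
\[
\text{(a)}\quad\diam(\skel(A))\geq2kR,\qquad\text{or}\qquad\text{(b)}\quad\spn(A)\geq2kR+1.
\]
We may suppose that $\cE$ is nonempty, so that $R\leq n$. For each $A\in\cE$ we fix a path in $\skel(A)$ and disjoint blocks $B_1,\ldots,B_k$, each consisting of $R$ consecutive edges, which occur in this order along the path.

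In case (a) any such choice will do. In case (b), define the position of a monomer to be the vertex itself or, for an edge, its lexicographically smaller endpoint. Adjacent monomers have positions at $\ell^\infty$ distance at most one, and there is a path in the skeleton between whose ends some coordinate of the position increases by at least $2kR$. Let $\tau_i$ be the first time at which this coordinate has increased by $iR$, and let $B_i$ consist of the first $R$ edges between times $\tau_{2i-2}$ and $\tau_{2i-1}$.

Delete one edge $f_i$ from each block $B_i$. This produces pieces $P_0,\ldots,P_k$, in which the path runs from $u_i$ to $v_i$, say. We call $P_1,\ldots,P_{k-1}$ the inner pieces. In case (b) every inner piece has span at least $R$, since $P_i$ contains the monomers visited at times $\tau_{2i-1}$ and $\tau_{2i}$. By \eqref{eq:madras} and \eqref{eq:span}, the sum of $\lambda^{-|P|}$ over all translation classes $P$ that can occur as inner pieces is at most
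\[
N=\begin{cases}Cn^{1/d}&\text{in case (a),}\\ CnR^{-q}&\text{in case (b).}\end{cases}
\]
We take $C\geq1$ here, so that $N\geq1/n$.

Each piece is a union of consecutive cells of the path. By (S1), these are also the cells of the path from $u_i$ to $v_i$ in $\skel(P_i)$. For an inner piece, the product defining $w_{\skel(P_i)}(u_i,v_i)$ is therefore an initial part of one of the two products in $W(f_i)$. In the same way, $w_{\skel(P_i)}(v_i,u_i)$ is an initial part of the oppositely directed product in $W(f_{i+1})$. All factors are at most one, so
\[
\prod_{i=1}^kW(f_i)\leq\prod_{i=1}^{k-1}w_{\skel(P_i)}(u_i,v_i)\,w_{\skel(P_i)}(v_i,u_i).
\]
Multiply this inequality by $\lambda^{-n}=\prod_{i=0}^k\lambda^{-|P_i|}$, and sum over $A\in\cE$ and over all choices of $f_1,\ldots,f_k$. On the left we apply item 2 of Theorem~\ref{thm:tips} to each block. On the right, (S2) allows us to sum freely over the marked pieces, at the cost of a factor $(4d)^k$. Each inner piece contributes at most $2^{10}N$, by item 1 of Theorem~\ref{thm:tips}. Each of the two outer pieces has one mark, and contributes at most $\sum_{m\leq n}ma_m\lambda^{-m}\leq n^2$. We conclude that
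\begin{equation}
\label{eq:cut}
\lambda^{-n}|\cE|\left(\frac{R^\kappa}{(3n)^{\kappa-1}}\right)^k\leq n^4(4d)^k\bigl(2^{10}N\bigr)^{k-1}.
\end{equation}
Together with \eqref{eq:lower} and $N\geq1/n$, this gives
\[
\P(A_n\in\cE)\leq e^{C\log^2n}\left(\frac{CNn^{\kappa-1}}{R^\kappa}\right)^k.
\]
The expression in parentheses is at most $C(n^\beta/R)^\kappa$ in case (a), and at most $C(n^\alpha/R)^{\kappa+q}$ in case (b). Take $R=\lceil C_1n^\beta\rceil$ or $R=\lceil C_1n^\alpha\rceil$ respectively, with $C_1=C_1(d)$ so large that it is at most $1/e$. Then
\begin{equation}
\label{eq:tail}
\P(A_n\in\cE)\leq e^{C\log^2n-k}\qquad\text{for every $k\geq1$.}
\end{equation}
Since $\diam(A)\leq\diam(\skel(A))+1$, both claims follow by taking $k=\lfloor ct\rfloor$ for a sufficiently small $c$. The numerical statements hold because $11.28<\kappa<11.29$.
\end{proof}

\begin{remark}
Kenyon and Winkler \cite{KW} asked for the expected diameter of a random planar continuum branched polymer, and the same proof bounds it by $O(n^{1-1/\kappa}\log^2n)=O(n^{0.912})$, even in the graph metric. Such a polymer is a labelled tree on $n$ vertices with an angle for each edge, such that the unit discs placed in contact along the edges at these angles have disjoint interiors. These configurations have total Lebesgue measure $(n-1)!\,(2\pi)^{n-1}$ \cite{BI,KW}. Dividing the measure by $n!$, which accounts for the distribution of the labels among the pieces, we have $a_n=\lambda^{n-1}/n$ with $\lambda=2\pi$. Case (a) of \eqref{eq:cut} then holds with measures in place of cardinalities, with $2\pi$ in place of $4d$ for the angle of each deleted edge, and with $N=1+\log n$. It remains to take $R=\lceil C n^{1-1/\kappa}\log n\rceil$ and $k=\lceil C\log n\rceil$.
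\end{remark}

Finally, we deduce the corollary by gluing animals of unequal sizes. The idea of improving Madras's bound in this way, by controlling the number of places at which a gluing can be undone, was used by Hammond \cite{Hammond} for self-avoiding polygons.

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Write $\theta_0=(d-1)/d$. For $j\geq1$, let $\mathcal D_j$ be the set of translation classes of animals with $2^j\leq|A|+1<2^{j+1}$. Give $A$ the weight $\lambda^{-|A|-1}$, and let $Z_j\leq2^j$ be the total weight of $\mathcal D_j$. Gluing two members of $\mathcal D_j$ gives a member of $\mathcal D_{j+1}$ whose weight is the product of their weights. By symmetry and the Loomis--Whitney inequality, the animals with $|\pr A|\geq c2^{j\theta_0}$ carry at least a proportion $1/d$ of the weight of $\mathcal D_j$. The triples $(A,A',h)$ therefore have total weight at least $c2^{j\theta_0}Z_j^2$.

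An animal $G\in\mathcal D_{j+1}$ arises from at most two triples for each choice of the added monomer. Fix a root of $\skel(G)$. The added monomer has one of the two glued animals among its descendants, and so has at least $|G|/8$ descendants. The monomers with this many descendants are covered by eight paths from the root, so $G$ arises at most $16(\diam(\skel(G))+1)$ times. Case (a) of \eqref{eq:tail} shows that $\diam(\skel(A_n))$ has mean at most $Cn^\beta\log^2n$. It follows that
\[
Z_{j+1}\geq c_0\,g_jZ_j^2,\qquad\text{where } g_j=j^{-2}2^{j(\theta_0-\beta)}
\]
and $c_0=c_0(d)>0$. Since $g_{j+1}\geq g_j/8$, the numbers $U_j=c_0g_jZ_j/8$ satisfy $U_{j+1}\geq U_j^2$. They grow at most exponentially in $j$, so $U_j\leq1$ for every $j$. Thus $Z_j\leq Cj^22^{j(\beta-\theta_0)}$. This implies the claim, because $\beta-\theta_0-1=-\theta_0(1+1/\kappa)$.
\end{proof}

\end{document}
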